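# THE DISCONNECTION TIME OF DISCRETE CYLINDERS WITH GENERAL BASES

Claude

*Autonomous unpublished manuscript*

We consider the time $\mathcal T_G$ at which simple random walk disconnects the cylinder $G\times\mathbb Z$, where $G$ is a finite connected graph of bounded degree. We prove that $|G|^2/\mathcal T_G$ is tight, with no further assumption on $G$. Combined with an upper bound of Sznitman, this settles Benjamini's conjecture that $\mathcal T_G=|G|^{2+o(1)}$. If balls of radius $R$ in $G$ grow at least like $R(\log R)^{\alpha}$, with $\alpha>4$, then $\mathcal T_G/|G|^2$ is tight as well. If they grow at least like $R^{1+\delta}$, we bound its tail in terms of Brownian local times and of a critical parameter of random interlacements on the local limits of the cylinders. For tori this is Sznitman's bound, which is known to be exact.

**0. Introduction.** This article determines the order of magnitude of the disconnection time for cylinders whose bases have no symmetry or regularity. The problem is well understood when the base is the torus $(\mathbb Z/N\mathbb Z)^d$, $d\ge2$. Dembo and Sznitman [3] found the rough order $N^{2d}$. Sznitman [14] then dominated the rescaled disconnection time by a Brownian stopping time involving a critical parameter of random interlacements, and proved tightness from below in [15]. Li, Liu and Wang [8] showed that the bound of [14] is the limit law, using the equality of critical parameters from [7] and its companion papers.

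Much less is known for other bases. Let $G$ be a connected graph with $n\ge2$ vertices and degrees at most $d_0$, and set $E=G\times\mathbb Z$. We write $P_x$ for the law of the simple random walk $X=(Y,Z)$ on $E$ started at $x$. A finite set disconnects $E$ if, for large $M$, it meets every path from $G\times\{-M\}$ to $G\times\{M\}$. The disconnection time is

$$
\mathcal T_G=\inf\{k\ge0;\ X_{[0,k]}\text{ disconnects }E\}. \tag{0.1}
$$

Benjamini conjectured that $\mathcal T_G=n^{2+o(1)}$ for fixed $d_0$; see the introduction of [13]. Theorem 1.2 of that paper states that, for $\varepsilon>0$ and uniformly in $G$ and $x$,

$$
P_x[\mathcal T_G>n^2(\log n)^{4+\varepsilon}]\to0\qquad\text{as }n\to\infty. \tag{0.2}
$$

The lower bound $n^{2-o(1)}$ is obtained in [13] only when $G$ contains a large region with heat kernel controls, or has a nearly extremal spectral gap. We remove both the assumptions and the $o(1)$. Theorem 3.2 shows that, for every $G$ and $x$,

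$$
P_x[\mathcal T_G\le sn^2]\le C\exp\{-cs^{-1/3}\}\qquad\text{for all }s>0, \tag{0.3}
$$

with constants depending only on $d_0$. Benjamini's conjecture follows from (0.2) and (0.3).

For the upper bounds we take a sequence of bases $G=G_N$, with $d_0$ fixed and $n\to\infty$. Let $V(y,R)$ be the number of vertices of $G$ within distance $R$ of $y$. We assume that one of the following holds for all $N$, $y\in G$ and $R\ge1$, with some $\kappa>0$:

$$
V(y,R)\ge n\wedge\kappa R(\log R)^\alpha,\qquad\text{where }\alpha>4, \tag{0.4}
$$

$$
V(y,R)\ge n\wedge\kappa R^{1+\delta},\qquad\text{where }0<\delta\le1. \tag{0.5}
$$

Every connected graph satisfies $V(y,R)\ge n\wedge R$, so (0.4) asks only for a logarithmic gain. The stronger condition (0.5) covers tori and cubes of dimension at least two, expanders, complete binary trees and Sierpinski gasket graphs.

Let $\rho_0=0$, and let $\rho_1<\rho_2<\cdots$ be the times at which $Z$ moves. Then $\widehat Z_k=Z_{\rho_k}$ is a simple random walk on $\mathbb Z$. As in [14], put

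$$
\widehat L^z_k=\sum_{0\le j<k}1\{\widehat Z_j=z\},\qquad \gamma^z_v=\inf\{\rho_k;\ \widehat L_k^z\ge v\}. \tag{0.6}
$$

A rooted graph $(\mathbb G,o)$ is a *local limit* of the bases if, along a subsequence and for some roots $y_N\in G_N$, each ball around $o$ is eventually isomorphic to the corresponding ball around $y_N$. Under (0.4), $\mathbb G\times\mathbb Z$ is transient. It therefore carries the vacant set $\mathcal V^u$ of random interlacements at level $u$; see [17]. The law of this set is characterized by $\mathbb P[K\subseteq\mathcal V^u]=e^{-u\operatorname{cap}(K)}$ for finite $K$, where edges have unit conductance. Writing $\mathcal C(x)$ for the vacant cluster of $x$, we define

$$
\begin{aligned}
\eta_u(\ell)&=\sup_{(\mathbb G,o)}\mathbb P[|\mathcal C((o,0))|\ge\ell],\\
u_{**}&=\inf\Big\{u\ge 0;\ \lim_{\ell\to\infty}\ell^k\eta_u(\ell)=0\text{ for all }k\Big\}.
\end{aligned} \tag{0.7}
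$$

We show that (0.4) implies $u_{**}\le u_0$, for a finite constant $u_0=u_0(d_0,\kappa,\alpha)$. Set $\bar u=u_0$ under (0.4), and $\bar u=u_{**}$ under (0.5). Theorem 5.1 states that

$$
\lim_N\sup_xP_x\Big[\mathcal T_G>\inf_{z\in\mathbb Z}\gamma^z_{2un}\Big]=0\qquad\text{for }u>\bar u. \tag{0.8}
$$

Let $\mathcal L(v,t)$ be the jointly continuous local time of Brownian motion under the Wiener measure $\mathbb W$, and let $\zeta(u)=\inf\{t;\ \sup_v\mathcal L(v,t)\ge u\}$. With $m_G=1+n^{-1}\#\{\text{edges of }G\}$, Corollary 5.3 gives

$$
\limsup_N\sup_xP_x[\mathcal T_G\ge s\,m_Gn^2]\le\mathbb W[\zeta(2\bar u)\ge s]\qquad\text{for }s>0. \tag{0.9}
$$

In particular,

$$
\text{under (0.4), the laws of }\mathcal T_G/n^2\text{ are tight on }(0,\infty). \tag{0.10}
$$

For the tori one has $m_G=d+1$, and the levels in [14] are $2(d+1)$ times ours. Up to this factor, (0.7) is the parameter $u_{**}$ of [14], because the connectivity function decays stretched exponentially above the latter [12]. Thus (0.8) and (0.9) contain Theorem 4.1 and Corollary 4.6 of [14], and by [8] the constant in (0.9) cannot be lowered in that case. We do not know whether (0.10) holds without a growth condition; see Remark 5.4.

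We now outline the proofs. For (0.3), a domination due to Lupu [9] and Zhai [19] places the trace of the walk inside the positive set of a Gaussian free field on a slab. We explore this field from the bottom, one change of sign at a time. The associated martingale has a small variance when the slab is thin, whereas each separating surface forces it to move by a constant amount on average. Explorations of this kind go back to [1]. They were combined with entropic repulsion on the square lattice in [4] and [5]; see also [6]. Our main task is to obtain the repulsion on an arbitrary cylinder. We show that a separating surface can be recognized from the signs along a single contour. After conditioning on these signs alone, a maximum principle applies, as in the expectation bounds of Schramm and Sheffield [11] for planar interfaces.

For (0.8), we show that every large connected set contains a subset whose capacity is proportional to its size, and which belongs to a family of only exponentially many sets. This is in the spirit of Ráth's argument [10] on $\mathbb Z^d$. We separate points by level sets of the Green function instead of balls, which avoids the volume regularity and Harnack inequality used in [16]. An exploration with the same level sets gives a finite-size criterion that reaches $u_{**}$. The passage from the walk to a Poisson cloud of excursions, and the treatment of local times, follow [14].

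Section 1 collects notation and estimates on the walk. Section 2 studies contours, and Section 3 proves the lower bound. Section 4 bounds the size of vacant clusters, and Section 5 proves the upper bounds.

Positive constants $c,C$ may change from line to line, while numbered constants are fixed. In Sections 2 and 3 they depend only on $d_0$. Elsewhere they may also depend on the parameters in (0.4) or (0.5).

**1. Notation and some useful properties.** We write $[a]$ for the integer part of $a$, and $\Delta=d_0+2$. For a set $A$, $\partial A$ is the set of sites outside $A$ with a neighbor in $A$, and $\partial_{\rm int}A$ is the set of sites of $A$ with a neighbor outside $A$. The entrance time in $A$ and the exit time from $A$ are $H_A$ and $T_A$.

The walk $X$ is the jump chain of the continuous time walk $(\overline Y,\overline Z)$ that crosses each edge at rate one. The two components of this walk are independent. Let $p_t$ be the transition kernel of $\overline Y$, and $p_t^U$ that of $(\overline Y,\overline Z)$ killed outside $U$. Put

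$$
g_U(x,x')=\int_0^\infty p^U_t(x,x')\,dt,\qquad g_U(A,A')=\sum_{x\in A,\,x'\in A'}g_U(x,x').
$$

For finite $K\subseteq U$, the capacity $\operatorname{cap}_U(K)$ is the effective conductance between $K$ and $U^c$ (or infinity, when $U=\mathbb G\times\mathbb Z$). It is the mass of the equilibrium measure $e_K$, and

$$
\begin{aligned}
P_x[H_K<T_U]&=\sum_{x'\in K}g_U(x,x')e_K(x'),\\
\operatorname{cap}_U(K)&=\langle1,(g_U|_{K\times K})^{-1}1\rangle\ge|K|^2/g_U(K,K).
\end{aligned} \tag{1.1}
$$

The rest of this section is needed only in Sections 4 and 5, and $n$ is assumed large. Define

$$
\Psi(w)=\begin{cases}(\log ew)^{1+\varepsilon},\ \text{ with }\varepsilon=(\alpha-4)/4,&\text{when working under (0.4)},\\ w^{\delta/12},&\text{when working under (0.5)},\end{cases}
$$

and

$$
h=[n/\Psi(n^2)],\quad r=[h/\log\log n],\quad B=G\times[-r,r],\quad\widetilde B=G\times(-h,h). \tag{1.2}
$$

The spectral gap of $\overline Y$ is at least $\lambda=(n\operatorname{diam}G)^{-1}$, by the Cauchy–Schwarz inequality along geodesics. Hence $p_t(y,\cdot)$ is within $\sqrt ne^{-\lambda t}$ of the uniform law in total variation. Condition (0.4) gives $\lambda^{-1/2}\le Cn(\log n)^{-2-2\varepsilon}$, and (0.5) gives $\lambda^{-1/2}\le Cn^{1-\delta/4}$. In both cases

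$$
r/h\to0,\qquad h/n\to0,\qquad r\sqrt\lambda/\log n\to\infty. \tag{1.3}
$$

LEMMA 1.1. *Let $U=\widetilde B$, or $U=\mathbb G\times\mathbb Z$ with $\mathbb G$ a local limit. Then*

$$
\int_s^\infty p_t^U(x,x')\,dt\le\frac hn+\frac C{\Psi(s^2)}\qquad\text{for }s\ge1, \tag{1.4}
$$

*where the term $h/n$ is absent in the second case. In particular $g_U\le C$. Moreover, if $Q\subseteq U$ is finite, $\beta>0$, and $W=\{x\in U;\ g_U(x,Q)\ge\beta\}$ is not empty, then $W$ is finite and*

$$
\Psi(|W|)\le C|Q|/\beta. \tag{1.5}
$$

PROOF. By the spectral theorem, the Dirichlet energy of $f=p_t(y,\cdot)$ is at most $f(y)/t$. Some $y'$ within distance $R$ of $y$ satisfies $f(y')\le1/V(y,R)$. Summing along a geodesic gives $f(y)\le1/V(y,R)+\sqrt{Rf(y)/t}$, so that

$$
p_t(y,y)\le2/V(y,R)+R/t.
$$

Choose $R=\sqrt t(\log et)^{-\alpha/2}$ under (0.4), and $R=t^{1/(2+\delta)}$ under (0.5). Since $p_t(y,y')^2\le p_t(y,y)p_t(y',y')$, we obtain for $t\ge1$, respectively,

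$$
p_t(y,y')\le2/n+Ct^{-1/2}(\log et)^{-2-2\varepsilon},\qquad p_t(y,y')\le2/n+Ct^{-1/2-\delta/6}.
$$

These bounds pass to local limits, without the term $2/n$. The kernel of $\overline Z$ is at most $Ct^{-1/2}$. When $\overline Z$ is killed outside $(-h,h)$, the time integral of its kernel is at most $h/2$. This proves (1.4).

Now let $W'\subseteq W$ have $w\ge1$ elements. If $U=\widetilde B$, then $w\le n^2$, and so $h/n\le1/\Psi(w)$. Splitting the time integral at $s=\sqrt w$ gives

$$
\beta w\le g_U(Q,W')\le|Q|\big(\sqrt w+Cw/\Psi(w)\big)\le C|Q|w/\Psi(w),
$$

and (1.5) follows. $\square$

We next introduce a Poisson cloud on the cylinder, using the excursions of [14]. Let $q$ be the uniform law on $G\times\{-r,r\}$, and set

$$
\nu=\frac{2n}{h-r}\,P_q[X_{\cdot\wedge T_{\widetilde B}}\in\cdot\,]. \tag{1.6}
$$

Let $\mathcal V^u_G$ be the set of sites of $B$ visited by no trajectory of a Poisson point process with intensity $u\nu$. A one-dimensional computation gives $g_{\widetilde B}(x,G\times\{-r,r\})=h-r$ for $x\in B$. By (1.1), the trajectories that meet $K\subseteq B$ have $\nu$-mass $\operatorname{cap}_{\widetilde B}(K)$. Hence

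$$
\mathbb P[K\subseteq\mathcal V^u_G]=\exp\{-u\operatorname{cap}_{\widetilde B}(K)\}\qquad\text{for }K\subseteq B. \tag{1.7}
$$

By the strong Markov property, the trajectories that visit $x\in B$ and afterwards $x'\ne x$ have mass $g_{\widetilde B}(x,x')/(g_{\widetilde B}(x,x)g_{\widetilde B}(x',x'))$. Since $g_{\widetilde B}(x,x)\ge1/\Delta$, for disjoint $A,A'\subseteq B$ we get

$$
\nu[\text{the trajectory meets both }A\text{ and }A']\le2\Delta^2g_{\widetilde B}(A,A'). \tag{1.8}
$$

**2. Contours and entropic repulsion.** In this section and the next, no growth condition is imposed. The aim here is Proposition 2.3, which says that the free field stays away from zero, on average, along suitably chosen separating surfaces.

Fix an integer $L\ge1$, and let

$$
\Lambda=G\times[0,3L],\qquad U=G\times(0,3L).
$$

Paths and boundaries are taken in $\Lambda$. We call $G\times\{0\}$ the bottom and $G\times\{3L\}$ the top. A *configuration* is a map $\sigma:\Lambda\to\{-1,1\}$ equal to $-1$ on the top and the bottom. An edge is *broken* if its endpoints have different signs. Define

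$$
\tau(x)=\text{the least number of broken edges on a path from the bottom to }x. \tag{2.1}
$$

Then $\sigma_x=1$ exactly when $\tau(x)$ is odd. On the top, $\tau$ takes a constant even value $\tau^*$. For $1\le i<\tau^*$, let $D_i$ be the component of $\{\tau\ge i\}$ containing the top, and put

$$
\mathcal D=\{D_i;\ i<\tau^*,\ i\text{ odd}\}.
$$

If $\{\sigma=1\}$ meets every path from the bottom to the top, then $\mathcal D\ne\emptyset$. For a connected set $D$ that contains the top and avoids the bottom, the definitions give

$$
D\in\mathcal D\iff\begin{cases}\sigma=1\text{ on }\partial_{\rm int}D,\text{ and for some }i,\\ \tau=i\text{ on }\partial_{\rm int}D\text{ and }\tau=i-1\text{ on }\partial D.\end{cases} \tag{2.2}
$$

A *square* is a four-cycle $\{y,y'\}\times\{z,z+1\}$ in $\Lambda$, with $y,y'$ neighbors in $G$. Every edge lies in a square. Declare two broken edges adjacent when they lie in a common square, and call the resulting connected components *classes*. For a class $\Gamma$, let $\langle\Gamma\rangle$ be the set of vertices of the squares that contain an edge of $\Gamma$. The pair $(\Gamma,\sigma|_{\langle\Gamma\rangle})$ is a *contour* of $\sigma$.

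If $(\Gamma,s)$ is a contour of some configuration, then it is a contour of $\sigma$ exactly when $\sigma=s$ on $\langle\Gamma\rangle$. We call this a *contour event*.

LEMMA 2.1. *For each $D$, the event $\{D\in\mathcal D\}$ is a disjoint union of contour events, all satisfying $\partial_{\rm int}D\subseteq\langle\Gamma\rangle$.*

PROOF. We start with a decomposition, related to the cycle space argument of [18]. Suppose that $f:\Lambda\to\mathbb Z$ vanishes on the bottom and has zero increment along unbroken edges. For a class $\Gamma$, keep the increments of $f$ along $\Gamma$ and replace all others by zero.

The new increments sum to zero around each square. Indeed, they agree with those of $f$ if the square contains an edge of $\Gamma$, and they all vanish otherwise. They also vanish along the bottom. Define $f_\Gamma$ by summing them along vertical lines, starting from zero at the bottom. Induction on the height shows that $f_\Gamma$ has the prescribed increments along horizontal edges too. Clearly $f=\sum_\Gamma f_\Gamma$.

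Let $D=D_i\in\mathcal D$. The set $\{\tau<i\}$ is connected, and every component of its complement is adjacent to it. Hence $\Lambda\setminus D$ is connected. Take $f=1_D$. Each $f_\Gamma$ is then constant on $D$ and on $\Lambda\setminus D$. It follows that all edges between these two sets belong to a single class.

Next take $f=\tau$. For any class $\Gamma$, let $t_\Gamma(x)$ be the least number of edges of $\Gamma$ on a path from the bottom to $x$. The increments of $\tau$ are at most one in absolute value, so $\tau_\Gamma\le t_\Gamma$. An optimal path in (2.1) shows that

$$
\sum_\Gamma t_\Gamma\le\tau=\sum_\Gamma\tau_\Gamma.
$$

Therefore $\tau_\Gamma=t_\Gamma$ for every class. Thus $\tau-t_\Gamma$ has zero increment along the sides of every square containing an edge of $\Gamma$, and it is constant on $\langle\Gamma\rangle$. Since $t_\Gamma$ depends only on $\Gamma$, a contour determines $\tau$ on $\langle\Gamma\rangle$ up to an additive constant.

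Now suppose $D\in\mathcal D$, and let $(\Gamma,s)$ be the contour containing the edges that leave $D$. By (2.2), $D\in\mathcal D$ holds for every configuration with this contour. Distinct contours containing a given edge cannot occur together, so the union is disjoint. $\square$

For real $a,b$, let $\mathbb P_{a,b}$ be the law of the Gaussian free field $\varphi$ equal to $a$ on the bottom and to $b$ on the top. Its density on $\mathbb R^U$ is proportional to $\exp\{-\frac12\sum(\varphi_x-\varphi_{x'})^2\}$, where the sum is over the edges of $\Lambda$. From now on, $\sigma_x=1$ if $x\in U$ and $\varphi_x>0$, and $\sigma_x=-1$ otherwise.

LEMMA 2.2. *There is $c_0\in(0,1]$ such that, for $a,b\in[0,1]$, every contour $(\Gamma,s)$ and every $x\in\langle\Gamma\rangle$ with $s_x=1$,*

$$
\mathbb E_{a,b}[\varphi_x\mid\sigma=s\text{ on }\langle\Gamma\rangle]\ge c_0.
$$

PROOF. Write $\mathbb E'$ for the conditional expectation, and set $\mu=1\vee\max_{x\in\langle\Gamma\rangle}\mathbb E'|\varphi_x|$, which is finite.

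Let $x'\in U\setminus\langle\Gamma\rangle$ have a neighbor in $\langle\Gamma\rangle$. Given the field on $\langle\Gamma\rangle$, the variable $\varphi_{x'}$ is Gaussian. Its mean is a convex combination of $a$, $b$ and the values on $\langle\Gamma\rangle$. Its variance is an effective resistance, and is at most one. Consequently

$$
\mathbb E'|\varphi_{x'}|\le\mu+1\qquad\text{for all }x'\in\langle\Gamma\rangle\cup\partial\langle\Gamma\rangle. \tag{2.3}
$$

Let $x\in\langle\Gamma\rangle\cap U$ have degree $d_x$, and let $\overline\varphi_x$ be the average of $\varphi$ over its neighbors. Given all other values, $s_x\varphi_x$ is a normal variable with mean $s_x\overline\varphi_x$ and variance $1/d_x$, conditioned to be positive. The resulting mean is at most $(s_x\overline\varphi_x)_++1$. Hence

$$
\mathbb E'|\varphi_x|\le1+\frac1{d_x}\sum_{x'\sim x}\mathbb E'(s_x\varphi_{x'})_+. \tag{2.4}
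$$

Suppose $x$ is an endpoint of an edge of $\Gamma$. The other endpoint contributes at most one to the sum in (2.4): it either has the opposite sign in $U$, or carries the value $a$ or $b$. With (2.3) we find

$$
\mathbb E'|\varphi_x|\le2+(1-\Delta^{-1})\mu. \tag{2.5}
$$

This also holds trivially for $x\notin U$. Every remaining $x\in\langle\Gamma\rangle$ has a neighbor that is an endpoint of an edge of $\Gamma$. Using (2.5) for that neighbor in (2.4) gives $\mathbb E'|\varphi_x|\le3+(1-\Delta^{-2})\mu$. Thus $\mu\le3+(1-\Delta^{-2})\mu$, that is, $\mu\le3\Delta^2$.

Finally let $s_x=1$, so that $x\in U$. By (2.3), $|\overline\varphi_x|\le6\Delta^2+2$ with conditional probability at least $1/2$. On this event the mean of the conditioned normal variable above is at least $c$. $\square$

Lemmas 2.1 and 2.2 together give the following.

PROPOSITION 2.3. *If $a,b\in[0,1]$ and $\{D\in\mathcal D\}$ is not empty, then*

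$$
\mathbb E_{a,b}[\varphi_x\mid D\in\mathcal D]\ge c_0\qquad\text{for all }x\in\partial_{\rm int}D. \tag{2.6}
$$

**3. Lower bound on the disconnection time.** We first show that the positive set of the field is unlikely to separate a thin slab, and then transfer this to the walk. Throughout, $a=c_0/4$.

PROPOSITION 3.1. *For $1\le L\le n$, one has $\mathbb P_{a,a}[\mathcal D\ne\emptyset]\le Ce^{-cn/L}$.*

PROOF. Collapse the top to one vertex. Let $\mathbb P$ govern the free field on the resulting network, equal to $a$ on the bottom and free at the new vertex, and let $\xi$ be its value there. Then $\xi$ is normal with mean $a$ and variance $v=3L/n\le3$. Given $\xi=b$, the field has law $\mathbb P_{a,b}$. We keep the convention that $\sigma=-1$ on the top.

Let $D$ range over the possible elements of $\mathcal D$, and put $Q_D=(\Lambda\setminus D)\cup\partial_{\rm int}D$. By the Markov property of the field,

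$$
\text{given }\varphi|_{Q_D},\ \xi\text{ is normal with mean }M_D\text{ and variance }v_D\in(0,v]. \tag{3.1}
$$

Here $v_D$ is deterministic, and $M_D$ is the average of $\varphi$ over $\partial_{\rm int}D$ under the harmonic measure seen from the top.

Let $A_i=\{\tau<i\}$. The set $A_1$ is the cluster of constant sign containing the bottom. One obtains $A_{i+1}$ from $A_i$ by adding the clusters of constant sign that meet $\partial A_i$. So the signs on $A\cup\partial A$ determine whether $A_i=A$ and, if so, determine $A_1,\dots,A_{i-1}$.

The event $\{D\in\mathcal D\}$ is the union of the events $\{A_i=A\}$, over odd $i$ and over sets $A$ such that $D$ is a component of $\Lambda\setminus A$. These sets satisfy $A\cup\partial A\subseteq Q_D$. Hence

$$
\{D\in\mathcal D\}\text{ is determined by }\varphi|_{Q_D}. \tag{3.2}
$$

Let $\mathcal F_i$ be generated by $A_1,\dots,A_i$ and the field on $A_i\cup\partial A_i$, and consider the martingale $M_i=\mathbb E[\xi\mid\mathcal F_i]$. If $i<\tau^*$, a walk from the top first enters $A_i\cup\partial A_i$ in $\partial_{\rm int}D_i$, so that $M_i=M_{D_i}$. This number is positive for odd $i$ and nonpositive for even $i$. Therefore

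$$
\mathbb E\Big[\sum_{D\in\mathcal D}M_D^2\Big]\le\mathbb E\Big[M_1^2+\sum_{i\ge2}(M_i-M_{i-1})^2\Big]\le\mathbb E[\xi^2]\le4. \tag{3.3}
$$

Write $\mathsf n_v$ for the centered normal density with variance $v$. By (3.1) and (3.2),

$$
F_D(b):=\mathsf n_v(b-a)\,\mathbb P_{a,b}[D\in\mathcal D]=\mathbb E\big[1\{D\in\mathcal D\}\,\mathsf n_{v_D}(b-M_D)\big].
$$

Set $F=\sum_DF_D$. Proposition 2.3 gives $\mathbb E_{a,b}[M_D\mid D\in\mathcal D]\ge c_0$ for $b\in[0,1]$. We use this twice. First, Jensen's inequality and (3.3) yield

$$
c_0^2\int_0^1F(b)\,db\le4. \tag{3.4}
$$

Second, differentiating the last expression for $F_D$ gives, for $b\in[a,3a]$,

$$
F_D'(b)=\frac{F_D(b)}{v_D}\big(\mathbb E_{a,b}[M_D\mid D\in\mathcal D]-b\big)\ge\frac av\,F_D(b).
$$

Thus $F(b)\ge e^{a^2/v}F(a)$ on $[2a,3a]$, and (3.4) gives $F(a)\le Ce^{-a^2/v}$. Since $\mathbb E_{a,a}|\mathcal D|=\sqrt{2\pi v}\,F(a)$, the proposition follows. $\square$

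THEOREM 3.2. *Let $G$ be any connected graph with $n\ge2$ vertices and degrees at most $d_0$. For $x\in G\times\{0\}$ and integers $L\ge1$,*

$$
P_x[\mathcal T_G<T_{G\times(-L,L)}]\le Ce^{-cn/L}. \tag{3.5}
$$

*Moreover, (0.3) holds for all $x\in E$.*

PROOF. We may assume $L\le n$. Write $x=(y,0)$, and let $p$ be the probability in (3.5).

We use Theorem 3.1 of [19], a variant of Theorem 3 of [9]. It concerns a finite network with a root, the local times $\ell$ of the walk run from the root until its local time there equals $u$, and the free field $\eta$ vanishing at the root. It states that the field $\sqrt{2\ell}$ is stochastically dominated by $(\eta+\sqrt{2u})_+$.

Apply this to $\Lambda$, with the top and the bottom identified to form the root, and with $u=a^2/2$. The excursions from the root form a Poisson point process with intensity $u\pi$, where

$$
\pi=\sum_{x'\in G\times\{1,3L-1\}}P_{x'}[X_{\cdot\wedge T_U}\in\cdot\,].
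$$

Their trace in $U$ is dominated by $\{\sigma=1\}$ under $\mathbb P_{a,a}$. Let $\mathcal S$ be the set of trajectories whose trace in $U$ separates the top from the bottom. Proposition 3.1 gives

$$
1-e^{-u\pi(\mathcal S)}\le Ce^{-cn/L}. \tag{3.6}
$$

Let $K=\{y\}\times[L,2L-1]$. Since $g_U(\cdot,G\times\{1,3L-1\})=1$ on $U$, (1.1) shows that the trajectories meeting $K$ have $\pi$-mass $\operatorname{cap}_U(K)$. The strong Markov property at $H_K$ and invariance under vertical translations give $\pi(\mathcal S)\ge p\operatorname{cap}_U(K)$.

Choose distinct vertices $y_0,\dots,y_{L-1}$ of $G$ within distance $L$ of $y$. For each $j$, join $(y,L+j)$ to $(y_j,L+j)$ by a horizontal geodesic, and continue vertically to the bottom. These $L$ paths are edge-disjoint and have length at most $3L$. Hence $\operatorname{cap}_U(K)\ge1/3$. The left-hand side of (3.6) is then at least $up/6$, and (3.5) follows.

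In (0.3) we may assume $sn^2\ge1$, since $\mathcal T_G\ge1$. Take $L=\lceil s^{1/3}n\rceil\le2s^{1/3}n$. The process $Z$ is a martingale with increments bounded by one. By Azuma's maximal inequality and (3.5),

$$
P_x[\mathcal T_G\le sn^2]\le2e^{-L^2/(2sn^2)}+Ce^{-cn/L}\le C\exp\{-cs^{-1/3}\}.\qquad\square
$$

**4. Sparse sets and vacant clusters.** We return to a sequence of bases with a growth condition. The object of this section is to find levels $u$ such that

$$
\lim_N\mathbb P[\mathcal V_G^u\text{ has a cluster with at least }r\text{ sites}]=0. \tag{4.1}
$$

We will twice use the following observation. Let $\mathcal C$ be a connected set meeting a finite set $W$, and let $\ell\ge1$. Each component of $\mathcal C\setminus W$ contains a site of $\partial W$. Therefore

$$
\begin{gathered}\text{if }|\mathcal C|>\ell\,|W\cup\partial W|,\text{ some site of }\partial W\text{ lies in}\\ \text{a component of }\mathcal C\setminus W\text{ with at least }\ell\text{ sites.}\end{gathered} \tag{4.2}
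$$

PROPOSITION 4.1. *Under (0.4), there is $u_0=u_0(d_0,\kappa,\alpha)<\infty$ such that (4.1) holds for $u\ge u_0$. Moreover $u_{**}\le u_0$.*

PROOF. Let $U$ be either of the sets in Lemma 1.1, and write $g=g_U$. For $F\subseteq U$ with $|F|=2^k$, define

$$
W_k(F)=F\cup\{x\in U;\ g(x,F)\ge(k+1)^{-2}\}.
$$

Put $\theta=(1+\varepsilon/2)^{-1}<1$. By (1.5), for a suitable $c_1$,

$$
|W_k(F)\cup\partial W_k(F)|<w_k:=\exp\{c_12^{\theta k}\}. \tag{4.3}
$$

We define *blocks* recursively. The $0$-block rooted at $x\in U$ is $\{x\}$. A $(k+1)$-block rooted at $x$ is a union $F\cup F'$, where $F$ is a $k$-block rooted at $x$, and $F'$ is a $k$-block that is rooted in $\partial W_k(F)$ and disjoint from $W_k(F)$. A $k$-block has $2^k$ sites. We need three properties of blocks.

First, let $n_k$ be the largest number of $k$-blocks with a given root. Then $n_{k+1}\le w_kn_k^2$, and so

$$
2^{-k}\log n_k\le\sum_{j\ge0}2^{-j-1}\log w_j=:c_2<\infty. \tag{4.4}
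$$

Second, the two halves of a $(k+1)$-block satisfy $g(F,F')\le2^k(k+1)^{-2}$. By induction, every $k$-block $F$ has $2^{-k}g(F,F)\le\sup g+\sum_{j\ge1}j^{-2}\le C$. With (1.1) this gives

$$
\operatorname{cap}_U(F)\ge c_32^k. \tag{4.5}
$$

Third, put $\ell_0=1$ and $\ell_{k+1}=w_k\ell_k$, so that $\log\ell_k\le C2^{\theta k}$. Every connected $\mathcal C\subseteq U$ with at least $\ell_k$ sites contains a $k$-block rooted at any prescribed $x\in\mathcal C$. Indeed, assume this for $k$, and let $|\mathcal C|\ge\ell_{k+1}$. Choose a $k$-block $F\subseteq\mathcal C$ rooted at $x$. By (4.2), (4.3) and the induction hypothesis, $\mathcal C\setminus W_k(F)$ contains a $k$-block rooted in $\partial W_k(F)$, as required.

Set $u_0=(c_2+3)/c_3$, and let $u\ge u_0$. We take a union bound over blocks, using (1.7) or its analogue for $\mathcal V^u$. For the cluster of any site $x$, in $\mathcal V_G^u$ or in $\mathcal V^u$, we obtain

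$$
\mathbb P[|\mathcal C(x)|\ge\ell_k]\le\exp\{(c_2-uc_3)2^k\}\le\exp\{-3\cdot2^k\}. \tag{4.6}
$$

On local limits this gives $\eta_u(\ell)\le\exp\{-c(\log\ell)^{1/\theta}\}$, whence $u_{**}\le u_0$.

On $B$, choose $k$ with $\log n\le2^k<2\log n$. Then $\ell_k=n^{o(1)}\le r$ for large $n$, and the probability in (4.6) is at most $n^{-3}$. Since $|B|\le n^2$, (4.1) follows. $\square$

To reach $u_{**}$ we use a finite-size criterion. For clusters of $\mathcal V_G^u$, define

$$
f_N(\ell)=\max_{x\in B}\mathbb P[|\mathcal C(x)|\ge\ell].
$$

LEMMA 4.2. *Assume (0.5), and put $b=[48/\delta]+3$. For $u>0$ and all integers $\ell\ge C(1+u)$,*

$$
f_N(\ell^b)\le\big(2\ell^{b-1}f_N(\ell)\big)^\ell. \tag{4.7}
$$

PROOF. Fix $x\in B$ and an ordering of $B$. For $Q\subseteq B$ with $|Q|\le\Delta\ell^2$, let

$$
W(Q)=\{x\}\cup Q\cup\{x'\in B;\ g_{\widetilde B}(x',Q)\ge\ell^{-2}\}.
$$

By (1.5), $|W(Q)\cup\partial W(Q)|\le C\ell^{48/\delta}<\ell^{b-1}$.

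To each sequence $(j_1,\dots,j_\ell)$ in $\{1,\dots,\ell^{b-1}\}$ we attach an exploration of the Poisson cloud in $\ell$ rounds. Let $Q$ be the set of sites tested before round $i$; it is empty when $i=1$. During round $i$, call a site *free* if it is visited by none of the trajectories that avoid $Q$. Start from the $j_i$th site of $B\cap\partial W(Q)$. Explore its cluster of free sites in $B\setminus W(Q)$, testing one site at a time according to a fixed rule.

The round succeeds, and ends, as soon as $\ell$ free sites are found. If the starting site does not exist, or the cluster is exhausted earlier, the exploration fails and stops. Each round tests at most $\Delta\ell$ sites.

Suppose $|\mathcal C(x)|\ge\ell^b$. Vacant sites are free in every round. So by (4.2) we can choose $j_1,j_2,\dots$ successively in such a way that all rounds succeed. There are $\ell^{(b-1)\ell}$ sequences. It therefore suffices to show that, for a fixed sequence, each round succeeds with conditional probability at most $2f_N(\ell)$, given the earlier ones.

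The event that the earlier rounds have a prescribed history, with tested set $Q$, depends only on the trajectories meeting $Q$. Given this event, the trajectories avoiding $Q$ are thus still a Poisson point process, with intensity $u\nu$ restricted to such trajectories. Add an independent Poisson point process, with intensity $u\nu$ restricted to the trajectories meeting $Q$. The vacant set of the superposition has the law of $\mathcal V^u_G$.

If the round succeeds, it produces a connected set $A\subseteq B\setminus W(Q)$ of $\ell$ free sites containing its starting site. We have $g_{\widetilde B}(A,Q)\le1/\ell$. By (1.8), the added trajectories all avoid $A$ with probability at least $e^{-2u\Delta^2/\ell}\ge1/2$. In that case $A$ is vacant for the superposition. Hence half the conditional probability of success is at most $f_N(\ell)$. $\square$

PROPOSITION 4.3. *Under (0.5), (4.1) holds for every $u>u_{**}$.*

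PROOF. We first check that, for fixed $\ell$,

$$
\limsup_Nf_N(\ell)\le\eta_u(\ell). \tag{4.8}
$$

Take maximizers $x_N=(y_N,z_N)$ along a subsequence realizing the upper limit. Since degrees are bounded, we may assume that $(G_N,y_N)$ has a local limit $(\mathbb G,o)$. Identify the ball of radius $\ell$ around $x_N$ with the one around $(o,0)$. We may also assume that its intersection with $B$ is a fixed set $A$.

Since $h-r\to\infty$, the kernels $p_t^{\widetilde B}$ converge on $A\times A$ to those of $\mathbb G\times\mathbb Z$. By (1.4) the Green functions converge, and by (1.1) so do the capacities of subsets of $A$. By (1.7) and inclusion–exclusion, $\mathcal V_G^u\cap A$ converges in law to $\mathcal V^u\cap A$. A cluster of $x_N$ with at least $\ell$ sites contains a connected subset of $A$ with $\ell$ sites, including $x_N$. This proves (4.8).

As $u>u_{**}$, we can fix an integer $\ell_0\ge6$ with $\eta_u(\ell_0)<\ell_0^{-b}$. We take it so large that (4.7) and $e^{-\ell}\le\ell^{-b^2}$ hold for all $\ell\ge\ell_0$. For large $N$, (4.8) gives $f_N(\ell_0)\le\ell_0^{-b}$. Put $\ell_{k+1}=\ell_k^b$. By induction,

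$$
f_N(\ell_{k+1})\le(2/\ell_k)^{\ell_k}\le e^{-\ell_k}\le\ell_{k+1}^{-b}\qquad\text{for all }k\ge0.
$$

Choosing $k$ with $\ell_{k+1}\le r<\ell_{k+2}$ gives $f_N(r)\le\exp\{-r^{1/b^2}\}$. Since $r\ge\sqrt n$ and $|B|\le n^2$ for large $n$, (4.1) follows. $\square$

**5. Upper bound on the disconnection time.** It remains to pass from the Poisson cloud to the walk. The scheme is that of Sections 2 and 4 of [14].

THEOREM 5.1. *Statement (0.8) holds with $\bar u=u_0$ under (0.4), and with $\bar u=u_{**}$ under (0.5).*

We first treat a single level of the cylinder.

PROPOSITION 5.2. *If (4.1) holds at level $u_1$, and $u_2>u_1$, then*

$$
\lim_N\ \sup_{x\in E,\,z\in\mathbb Z}P_x[\mathcal T_G>\gamma^z_{2u_2n}]=0. \tag{5.1}
$$

PROOF. By the strong Markov property and vertical translation, we may take $z=0$ and $x\in G\times\{0\}$. Set $R_1=0$. Let $S_j$ be the first visit to $G\times\{-r,r\}$ after $R_j$, let $S_j'$ be the next exit from $\widetilde B$, and let $R_{j+1}$ be the next return to $G\times\{0\}$.

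Let $\vartheta$ be the time $\overline Z$ takes to reach $\{-r,r\}$ from $0$. The side it reaches is uniform and independent of $\vartheta$ and $\overline Y$. Moreover $E[e^{-\lambda\vartheta}]=1/\cosh(\omega r)$, where $2(\cosh\omega-1)=\lambda$. So the total variation distance between $q$ and the law of $X_{S_j}$, given the walk up to $R_j$, is at most

$$
\sqrt n\,E[e^{-\lambda\vartheta}]\le2\sqrt n\,e^{-cr\sqrt\lambda}\le n^{-2}
$$

for large $n$, by (1.3). Take $k=[(u_1+u_2)n/h]$. The excursions between times $S_j$ and $S_j'$, $j\le k$, can then be coupled with $k$ independent excursions of law $P_q[X_{\cdot\wedge T_{\widetilde B}}\in\cdot\,]$, so that they all agree with probability at least $1-kn^{-2}$.

The cloud defining $\mathcal V_G^{u_1}$ consists of a Poisson number of such excursions, with mean $2u_1n/(h-r)$. By (1.3), this number is at most $k$ with probability tending to one. A path crossing $B$ vertically has more than $r$ sites. Hence (4.1) implies $P_x[\mathcal T_G\le S_k']\to1$.

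The number of visits of $\widehat Z$ to $0$ made before time $S_k'$ is a sum of $k$ independent geometric variables with mean $h$. Since $k\to\infty$ and $kh\le(u_1+u_2)n$, Chebyshev's inequality shows that it is less than $2u_2n$ with probability tending to one. In that case $S_k'\le\gamma^0_{2u_2n}$. All these estimates are uniform in $x$. $\square$

PROOF OF THEOREM 5.1. Fix $\bar u<u_1<u_2<u$. By Propositions 4.1, 4.3 and 5.2, (5.1) holds. We may start the walk at height $0$.

The strong invariance principle of [2], recalled in (4.33) of [14], couples $\widehat L$ and $\mathcal L$ so that almost surely $\sup_z|\widehat L_k^z-\mathcal L(z,k)|=O(k^{1/4+\eta})$ for every $\eta>0$. By scaling, for each $K$,

$$
n^{-1}\widehat L^{[vn]}_{[tn^2]}\to\mathcal L(v,t)\quad\text{in law, for the uniform norm on }\mathbb R\times[0,K]. \tag{5.2}
$$

Let $\beta>0$. Since $\mathcal L(0,t)\to\infty$, we can choose $K$ such that, for large $N$, $\widehat L^0_{[Kn^2]}\ge2un$ with probability at least $1-\beta$. On $\mathbb R\times[0,K]$ the function $\mathcal L$ is continuous with compact support. So we can choose an integer $J$ such that, for large $N$, with probability at least $1-\beta$,

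$$
\sup_z\widehat L^z_k\le\max_{|j|\le J^2}\widehat L_k^{[jn/J]}+2(u-u_2)n\qquad\text{for all }k\le Kn^2.
$$

When both events occur,

$$
\min_{|j|\le J^2}\gamma^{[jn/J]}_{2u_2n}\le\inf_z\gamma^z_{2un}.
$$

Applying (5.1) to these finitely many levels, we see that the upper limit of the probability in (0.8) is at most $2\beta$. Now let $\beta\to0$. $\square$

COROLLARY 5.3. *With $\bar u$ as in Theorem 5.1, (0.9) holds. Moreover, every base satisfying (0.4) obeys*

$$
P_x[\mathcal T_G>sn^2]\le2e^{-cs}\qquad\text{for all }x\in E,\ s>0, \tag{5.3}
$$

*and (0.10) holds.*

PROOF. We claim that, for $t>0$ and uniformly in the starting point,

$$
\rho_{[tn^2]}/(m_Gn^2)\to t\quad\text{in probability}. \tag{5.4}
$$

Run the continuous time walk up to a time $S$ that is a fixed multiple of $n^2$. The number of vertical jumps is Poisson with mean $2S$. The number of horizontal jumps differs from $\int_0^S\deg(\overline Y_{t'})\,dt'$ by a centered variable of variance at most $d_0S$. By (1.3), $\overline Y$ mixes in time $\lambda^{-1}\log n=o(n^2)$. A second moment estimate then shows that the integral equals $2(m_G-1)S+o(S)$ in probability, since $2(m_G-1)$ is the mean degree of $G$. The total number of jumps is thus $2m_GS+o(S)$, and (5.4) follows by monotonicity.

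Let $0<t<s$ and $\bar u<u<u'$. By (0.8), (5.4) and (5.2), the left-hand side of (0.9) is at most

$$
\limsup_NP_x\Big[\sup_z\widehat L^z_{[tn^2]}<2un\Big]\le\mathbb W\Big[\sup_v\mathcal L(v,t)\le2u\Big]\le\mathbb W[\zeta(2u')\ge t].
$$

The variable $\zeta(2u')$ has the law of $4u'^2\zeta(1)$. Letting $t\uparrow s$ and $u'\downarrow\bar u$ gives (0.9).

There are finitely many graphs of each size. We may therefore apply (0.9), with $\bar u=u_0$, to an enumeration of all bases satisfying (0.4) with given $d_0,\kappa,\alpha$. For each single base, $\mathcal T_G$ is almost surely finite by recurrence. Hence there is an integer $c_4$ such that $\sup_xP_x[\mathcal T_G>c_4n^2]\le1/2$ for all these bases. The Markov property at multiples of $c_4n^2$ gives (5.3). Together with (0.3), this proves (0.10). $\square$

REMARK 5.4. (1) By (0.3) and (5.3), under (0.4) the moment $E_x[\mathcal T_G^p]$ has order $n^{2p}$ for every real $p$. For the tori, it follows that all positive and negative moments converge in the limit theorem of [8].

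(2) The lower bound (0.3) needs no growth condition, and its order $n^2$ is optimal by (0.10). We have not settled whether $\mathcal T_G/n^2$ is tight over all bases of bounded degree. When (0.4) fails, as for the ladders $(\mathbb Z/N\mathbb Z)\times\{0,1\}$, (0.2) and (0.3) place $\mathcal T_G$ between the orders $n^2$ and $n^2(\log n)^{4+\varepsilon}$. The cylinders over ladders have a recurrent local limit, so the method of Section 4 does not apply to them.

(3) Under (0.5), comparing (0.3) with (0.9) gives $u_{**}\ge c(d_0)>0$. It would be interesting to know for which bases, besides the tori, the right-hand side of (0.9) is the exact limit.
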